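\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\D{\mathbb D}
\newcommand\E{\mathbb E}
\newcommand\Qbar{\overline{\mathbb Q}}
\newcommand\cA{\mathcal A}
\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cW{\mathcal W}
\newcommand\fg{\mathfrak g}
\newcommand\fk{\mathfrak k}
\newcommand\fc{\mathfrak c}
\newcommand\ab{\mathrm{ab}}
\newcommand\tor{\mathrm{tor}}
\newcommand\hhat{\hat h}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\Lie}{Lie}
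\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Points of small height on families of abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Zhang's conjecture on small specializations of a section in relative dimension two. In a family of abelian surfaces over a curve over $\Qbar$, with geometrically simple generic fiber, the N\'eron--Tate height of a non-torsion section $P$ is bounded below by a positive constant outside finitely many fibers. This completes the relative Bogomolov conjecture for abelian surfaces. We intersect $nP$ with the zero section on an integral model and prove two statements about the archimedean part of the intersection number: (1) if $P$ has small specializations, it is at most $C\log^2 n$; and (2) because the Betti map of $P$ is curved, it exceeds $cn$ for infinitely many $n$.
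\end{abstract}

\maketitle

\section{Introduction}

Let $\pi:\cA\to S$ be an abelian scheme of relative dimension two over a smooth curve, and let $P$ be a section, all defined over $\Qbar$. The torsion values of $P$ are governed by the following theorem \cite{MZ}.

\begin{theorem}[Masser--Zannier]\label{MZ}
If the generic fiber of $\cA$ is geometrically simple and $P$ is not torsion, then $P(s)$ is torsion for only finitely many $s\in S(\Qbar)$.
\end{theorem}

\begin{remark}
Gao and Habegger \cite{GH} have extended this to all relative dimensions and all bases. These proofs count rational points on transcendental sets, and they give no information on points of small positive height.
\end{remark}

Let $\hhat$ be the fiberwise N\'eron--Tate height of a symmetric, relatively ample line bundle. In his 1998 ICM address \cite[\S4]{ZhICM}, Zhang conjectured that, for a non-isotrivial simple family of dimension at least two, the finiteness persists when ``torsion'' is replaced by ``of sufficiently small height.'' (We consider a single section, as in \cite{Ca,DGH}.) We prove this for surfaces, with no condition on the endomorphisms or on the degenerate fibers.

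\begin{theorem}\label{main}
If the generic fiber of $\cA$ is geometrically simple and $P$ is not torsion, then there is an $\epsilon>0$ such that $\{s\in S(\Qbar):\hhat(P(s))\le\epsilon\}$ is finite.
\end{theorem}

For example, take the Jacobians of the curves $y^2=x^6+x+t$, studied in \cite{MZ} in connection with Pell's equation. The difference of the two points at infinity has height greater than some fixed $\epsilon>0$ for all but finitely many $t\in\Qbar$.

Theorem \ref{main} is the missing case, in relative dimension two, of the relative Bogomolov conjecture of Dimitrov, Gao and Habegger \cite[Conjecture 1.2]{DGH}.

\begin{theorem}\label{RBC}
Let $\cA\to S$ be an abelian scheme of relative dimension two over a smooth irreducible variety over $\Qbar$. Let $X\subset\cA$ be an irreducible subvariety dominating $S$, with $\operatorname{codim}X>\dim S$. Assume that its geometric generic fiber is irreducible and lies in no proper algebraic subgroup. Then $\{x\in X(\Qbar):\hhat(x)\le\epsilon\}$ is not Zariski dense in $X$ for some $\epsilon>0$.
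\end{theorem}

The conjecture was known for constant and isotrivial families \cite{Ul,Zh,DGH}, and for products of elliptic families by work of DeMarco and Mavraki \cite{DM} and K\"uhne \cite{Ku}. For products one compares the limit measures of small points coming from the different factors. As K\"uhne points out, this breaks down for simple families; in Picard number one there is only one measure. Carney \cite{Ca} showed that Zhang's conjecture is equivalent to the positivity of an arithmetic self-intersection number.

Our starting point is that, on an abelian surface, the square of a symmetric polarization is a multiple of the zero section. Xie and Yuan \cite{XY} used relations of this kind for the geometric Bogomolov conjecture. If $P$ has small points, the arithmetic intersection of $nP$ with the zero section should therefore vanish. Its finite part is essentially nonnegative. Its archimedean part behaves like the error term in a lattice point problem, and we show that it takes large positive values. The argument needs the zero section to have codimension two, and we do not treat relative dimension three or more.

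\subsection{Arithmetic and analytic statements}\label{statements}
From now on, the generic fiber $A$ is geometrically simple and not isotrivial, and $P$ is not torsion. Isogenies, finite base changes and replacing $P$ by a nonzero multiple do not affect Theorem \ref{main}. So we may assume the following \cite{FC}. The curve $S$ and its smooth completion $\bar S$ are defined over a number field $K$. The surface $A$ is principally polarized, with rational $2$-torsion. It extends to a semiabelian scheme $\cG\to\cS$ over a regular projective model of $\bar S$, with zero section $O$. Finally, $S$ is the full locus of good reduction in $\bar S$. We call the other points \emph{cusps}, and we write $\Sigma=S(\C)$ for the union over all embeddings of $K$.

We say that $P$ \emph{has small points} if $\hhat(P(s_j))\to0$ for a sequence of distinct $s_j\in S(\Qbar)$. We say that $P$ is \emph{normalized} if:
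\begin{enumerate}
\item[(N1)] $P$ extends to a section of $\cG\to\cS$;
\item[(N2)] at the generic point of each curve $C\subset\cS$ along which $\cG$ is not abelian, $P$ lies in the toric part of $\cG$;
\item[(N3)] the only torsion value of $P$ on $\bar S$ is $0$.
\end{enumerate}

\begin{prop}\label{normalize}
If $P$ has small points, then a nonzero multiple of $P$ is normalized on a regular blow-up of $\cS$.
\end{prop}

In \S\ref{green} we construct a Green current $\fg$ for the zero section of $\cA(\C)$. It depends on an auxiliary parameter $r_0\in(0,1)$. For normalized $P$ and $n\ne0$, put
$$F(n)=\int_\Sigma P^*([n]^*\fg-\fg).$$
The singularities along $O$ cancel, and the integral converges.

\begin{theorem}\label{upper}
If $P$ is normalized and has small points, then $F(n)\le C\log^2n$ for some $C$ and all $n\ge2$.
\end{theorem}

\begin{theorem}\label{lower}
If $P$ is normalized and $r_0$ is small enough, then $\limsup_{n\to\infty}F(n)/n>0$.
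\end{theorem}

\subsection{Proof of Theorems \ref{main} and \ref{RBC}}
Isotrivial families are covered by \cite[Proposition 4.1]{DGH}. A non-isotrivial counterexample to Theorem \ref{main} can be normalized by Proposition \ref{normalize}, and then Theorems \ref{upper} and \ref{lower} contradict each other.

In Theorem \ref{RBC} we have $\dim X\le1$. So either $S$ is a point and the family is constant, or $S$ is a curve and $X$ is a section. Isotrivial families are again covered by \cite{DGH}, non-simple ones by \cite[Theorem 1]{Ku}, and the rest by Theorem \ref{main}. \qed

\section{Betti coordinates}\label{betti}

In this section we fix the analytic notation and describe the Betti map of $P$. We write $e(x)=e^{2\pi ix}$ and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. For $(1,1)$-forms, $|\psi|\ll\alpha$ means that $|\psi(\xi,\bar\xi')|^2\ll|\alpha(\xi,\bar\xi)\alpha(\xi',\bar\xi')|$ for all vectors $\xi,\xi'$.

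\subsection{Uniformization}
Locally on $\Sigma$ the fibers are $\C^2/(\Z^2+\tau\Z^2)$. Put $Y=\Im\tau$. A point $x=b_1+\tau b_2$ of the Lie algebra has Betti coordinates $(b_1,b_2)\in\R^4$ and Hodge norm $|x|^2=\bar x^tY^{-1}x$. For vector-valued $(1,0)$-forms put $[\alpha,\alpha']=\frac i2\alpha^tY^{-1}\wedge\bar\alpha'$, and set
$$\beta=dx-d\tau\,b_2,\qquad \omega=[\beta,\beta],\qquad \theta=\tfrac i2\,d\tau\,Y^{-1}.$$
The Chern connection of the Hodge metric satisfies
\begin{equation}\label{nabla}
\nabla(x+\lambda)=\beta+\theta\,\overline{(x+\lambda)}\qquad\text{for every period }\lambda .
\end{equation}
Its first Chern form is $c_1=-\frac i{2\pi}\operatorname{tr}\theta\wedge\bar\theta$. Let $\omega_0$ be the hyperbolic area form of $\Sigma$. By the Schwarz lemma, $\theta$ is bounded in the hyperbolic metric.

Translations by sections with constant Betti coordinates are holomorphic and preserve $\beta$. Averaging over them gives an operator $\Av$ on currents that commutes with $\partial$ and $\bar\partial$.

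Let $q=e(\sigma)\in\D$ be a coordinate at a cusp of toric rank $g_0\in\{1,2\}$. Then $\tau=\sigma B+\tau_0(q)$, where $\tau_0$ is holomorphic, and $B$ is positive definite in its upper left $g_0\times g_0$ block and zero elsewhere. Over $\D$, the group $\cG$ is a quotient of $\C^2\times\D$. We write $x=(x_\tor,x_\ab)$ with $x_\tor\in\C^{g_0}$, and $|x|_e$ for the Euclidean norm.

Fix a rational function $f$ whose poles are exactly the cusps. Put $y=\log(3+|f|^2)$ and $\|x\|^2=y|x|^2$. Near a cusp,
$$y\asymp\Im\sigma,\qquad\omega_0\asymp|d\sigma|^2/y^2,\qquad\|x\|^2\asymp|x_\tor|_e^2+y|x_\ab|_e^2 .$$
In particular $\|\lambda\|\gg1$ for nonzero periods $\lambda$, uniformly on $\Sigma$.

Let $L$ be a symmetric rigidified line bundle defining twice the polarization. Let $\cL$ be its extension to $\cG$ with $[2]^*\cL=4\cL$. Pulled back to $\C^2\times\D$, it has a frame of canonical norm
\begin{equation}\label{frame}
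\exp\big(-2\pi\,\Im x^t\,Y^{-1}\Im x\big).
\end{equation}
So the canonical metric, whose curvature is $2\omega$, is continuous on $\cG(\C)$. Along a section of $\cG$ over $\D$ we have $Bb_2=O(1/y)$, so $\omega\ll\omega_0/y$ there.

\subsection{The Betti map of $P$}
Let $z$ be a logarithm of $P$, and let $b$ denote its Betti coordinates. This is a multivalued real-analytic map $\Sigma\to\R^4$. It is conformal, since $P^*\beta$ has type $(1,0)$.

\begin{lemma}\label{saddle}
On each component of $\Sigma$:
\begin{enumerate}
\item[(a)] $\gamma\cdot b$ is nonconstant for every nonzero $\gamma\in\R^4$;
\item[(b)] for some $\gamma\in\Z^4$, the function $\gamma\cdot b$ has a nondegenerate saddle at a point where $db\ne0$;
\item[(c)] at almost every point, the image of $db$ contains no vector $nb+\lambda$ with $0\ne(n,\lambda)\in\Z\times\Z^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be a local coordinate. Since $A$ has no isotrivial part and $\Z P$ is Zariski dense, $z_1$ and $z_2$ are algebraically independent over $\C(\tau)$ \cite[Theorem 3]{An}. Suppose $\gamma\cdot b$ is constant. Treating $\bar u$ as an independent variable and freezing it, as in \cite{ACZ}, gives a nontrivial linear relation among $1,z_1,z_2$ over $\C(\tau)$. This proves (a).

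The vectors $b_{\bar u}$ and $b_{\bar u\bar u}$ lie in the kernel $V\subset\C^4$ of $(b_1,b_2)\mapsto b_1+\tau b_2$, and $\C^4=V\oplus\bar V$. If they were always proportional, the span of $b_u,b_{\bar u},b_{u\bar u}$ would be stable under differentiation, contradicting (a). So $b_u,b_{\bar u},b_{uu},b_{\bar u\bar u}$ form a basis at a general point. There, a real $\gamma\ne0$ annihilating $b_u,b_{\bar u},b_{u\bar u}$ has $\gamma\cdot b_{uu}\ne0$ and gives a nondegenerate saddle. This persists for nearby rational $\gamma$, proving (b).

If (c) fails, analyticity gives $nb+\lambda=fb_u+\bar fb_{\bar u}$ on an open set, for some function $f$. Differentiating in $u$ and applying the $\gamma$ attached to each point gives $f=0$. Then $nb+\lambda=0$, which is impossible.
\end{proof}

Assume that $P$ is normalized. We give $\Sigma$ the metric induced by $b$ and $\|\cdot\|$. Its area form $dA=y\,P^*\omega$ has finite mass. Let $B_n$ be the union of the coordinate discs $|q|\le n^{-2}$ around the zeros of $P$ in $\bar S(\C)$.

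\begin{lemma}\label{charts}
Up to a finite set, $\Sigma$ is covered by holomorphically immersed discs $U_i=\{|u|<\delta_i\}$, $\delta_i\le1$, with the following properties.
\begin{enumerate}
\item[(a)] In a basis of $\R^4$ that is orthonormal at $u=0$, the map $b$ and the Gram matrix $\Gamma$ of $\|\cdot\|$ extend holomorphically to $\{u\in\C^2:|u|<\delta_i\}$. The map $db(0)$ is isometric, and
$$|db(u)-db(0)|+|\Gamma(u)-I|\le|u|/(100\delta_i).$$
\item[(b)] There are constant weights, which we absorb in the symbol $\int_{U_i}$, and functions $0\le\chi_i\ll1$ supported in $|u|\le\delta_i/4$, with $|d\chi_i|\ll1/\delta_i$, such that for $\phi\ge0$,
$$\sum_i\int_{U_i}\chi_i\phi\,dA=\int_\Sigma\phi\,dA,\qquad\sum_i\int_{U_i}\phi\,dA\ll\int_\Sigma\phi\,dA .$$
\item[(c)] The discs with $\delta_i\le x$ cover an area $O(x^2)$. For large $n$, those with $\delta_i\ge n^{-3/5}$ miss $B_n$.
\end{enumerate}
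\end{lemma}

\begin{proof}
At a point of $\Sigma$, write $P^*\beta=f\,dq$ with $f=z'-\tau'b_2$. Then $\partial f/\partial\bar q=O(|f|)$, so the lowest Taylor term of $f$ has the form $cq^k$. Thus the zeros of $db$ are isolated. Near a zero of $db$ or of $P$ we use discs $|q-q_0|<\epsilon|q_0|$, with $\delta\asymp|q_0|^{k+1}$.

At a cusp, (N2) lets us choose $z$ holomorphic with $z_\ab(0)=0$. If $\Im z(0)\ne0$, then
$$P^*\beta=-\big(\Im z(0)/\Im\sigma+O(y^{-2})\big)\,d\sigma,$$
with the error measured in $\|\cdot\|$. We then use hyperbolic discs of radius $\epsilon$, with $\delta\asymp1$. If $z(0)$ is real, write $z=z(0)+cq^k+\cdots$ with $c\ne0$. Then $b_2=O(|q|^k)$ and $Bb_2=O(|q|^k/y)$, so
$$P^*\beta=2\pi ikq^k\,(c+O(1/y))\,d\sigma .$$
We then use discs $|\sigma-\sigma_0|<\epsilon$, with $\delta\asymp|q_0|^k\|c\|$.

In each case the same formulas, with the conjugate variable treated as independent, bound the complex extensions. For small $\epsilon$, Cauchy's estimate and a linear rescaling give (a). The rest of $\Sigma$ is compact. We can choose the cover with bounded overlap, except that a hyperbolic disc wraps $\asymp y$ times around its cusp; such a disc gets weight $1/y$. This gives (b), and (c) follows from the values of $\delta$.
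\end{proof}

\section{Places of bad reduction}

In this section we assume that $P$ has small points $s_j$, and we prove Proposition \ref{normalize}.

\subsection{Equidistribution}
We use the adelic line bundles of Yuan and Zhang \cite{YZ}. The bundle $L$ has a nef adelic extension $\bar L$ on $\cA$ with height $\hhat$ \cite[Theorem 6.1.1]{YZ}. Put $\bar M=P^*\bar L$ and $\bar H=\bar L+\pi^*\bar M$. By the Lang--N\'eron theorem $\deg M>0$, so the geometric self-intersection $H^3$ is positive.

Fix integers $n_i$ such that every curve in $A$ contains only finitely many $n_iP$. For $j$ large in terms of $i$, the points $n_iP(s_j)$ form a generic sequence whose $\bar H$-height tends to zero. The essential minimum of a nef bundle is at least its normalized self-intersection \cite[Theorem 5.3.3]{YZ}. Hence $\bar M^2=\bar H^4=0$.

We identify a real number with the trivial bundle of that constant height. For an integrable $\bar N$ on $\cA$, define $c(\bar N)$ by $\bar H^3\cdot(\bar N-c(\bar N))=0$. Yuan's inequality states that $\widehat{\rm vol}(\bar D-\bar E)\ge\bar D^4-4\bar D^3\bar E$ for nef $\bar D,\bar E$ \cite[Theorem 5.2.2]{YZ}. It gives a constant $C$ such that, for small rational $\epsilon\neq0$, some multiple of
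\begin{equation}\label{big}
\bar H+\epsilon(\bar N-c(\bar N))+C\epsilon^2
\end{equation}
has a nonzero section of norm at most $1$ at every place.

The same argument on $S$ shows that the heights of the $s_j$ for any integrable bundle converge. In particular they are bounded, and for every section $Q$ the limit
$$a(\bar N,Q)=\lim_j h_{\bar N}(Q(s_j))$$
exists and is a fixed positive multiple of $\bar M\cdot Q^*\bar N$. If $\bar N$ is given by a function $\phi$ on $\cA_v^{\rm an}$, it equals $\int\phi\circ Q\,d\mu_v$, where $\mu_v$ is a positive multiple of $c_1(\bar M)_v$. Evaluating the sections of \eqref{big} gives, for every torsion section $\xi$,
\begin{equation}\label{equi}
a(\bar N,n_iP+\xi)\longrightarrow c(\bar N).
\end{equation}
By approximation, $\int\phi(n_iP+\xi)\,d\mu_v$ has a limit independent of $\xi$ for every continuous $\phi$ with compact support. These statements survive a finite extension of $K$ or a finite cover of $S$, and we make such extensions freely when applying them.

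\subsection{A zero estimate}
Fix a projective model of $A$ over $\bar S_{\Qbar}$, polarized by an extension of a power of $L$. For an effective divisor $\Delta$ on $A$, let $d_0(\Delta)$ be its degree, and let $d(\Delta)$ be the degree of its closure. The closure of the point $nP$ has degree $\asymp n^2$.

\begin{lemma}\label{zero}
If $d(\Delta)\le k$, the number of $n\in[N,2N]$ for which $\Delta$ has multiplicity at least $k/(N\log^2N)$ at $nP$ is $o(N)$, uniformly in $\Delta$ and $k$.
\end{lemma}

\begin{proof}
For a prime divisor, let $\mu$ be the essential minimum of $1$ plus the geometric N\'eron--Tate height. Zhang's inequalities over function fields \cite{Gu} give $d\asymp d_0\mu$. For $J$ a power of $2$, let $\Delta_J$ be the part of $\Delta$ with $J\le\sqrt\mu<2J$. The parts with $J\ge N^{2/3}$ have total $d_0\ll kN^{-4/3}$, so their multiplicities are negligible.

If the lemma fails, some $\Delta_J$ with $J\le N^{2/3}$ has multiplicity $\gg k/(N\log^3N)$ at $nP$ for all $n$ in a set $\cN\subset[N,2N]$ of size $\gg N/\log N$. Let $C$ be a large integer, and consider the gaps of $\cN$ within each residue class modulo $CJ$. We find $j$ with $CJ\le j\ll J\log N$ and $|\cN\cap(\cN+j)|\gg N/\log^2N$.

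By the triangle inequality, the components of $\Delta_J+jP$ satisfy $2J\le\sqrt\mu\ll J\log N$. So this divisor has no component in common with $\Delta_J$, and $d(\Delta_J+jP)\ll k\log^2N$. B\'ezout's theorem for the two closures gives
$$\frac N{\log^2N}\cdot N^2\cdot\Big(\frac k{N\log^3N}\Big)^2\ll k^2\log^2N,$$
which is false for large $N$.
\end{proof}

\subsection{The tropical Betti map}
Let $\mathfrak p$ be a closed point of $\cS$ above a place $v$, and let $g_0$ be the toric rank at $\mathfrak p$. The set $U\subset S_v^{\rm an}$ of points specializing to $\mathfrak p$ has finitely many connected components. Over $U$, the family is a quotient $\tilde G/\iota(\Z^{g_0})$, where $\tilde G$ is an extension by $\mathbb G_m^{g_0}$ of an abelian scheme $E$ with good reduction \cite{BL,FC}.

Let $\val:\tilde G^{\rm an}\to\R^{g_0}$ be the valuation map. The matrix $\Phi=\val\circ\iota$ is positive definite, and $\mathbf t=\Phi^{-1}\val$ descends to a continuous map $\cA^{\rm an}_U\to(\R/\Z)^{g_0}$. It takes rational values at classical points, and it vanishes at exactly those that extend to integral points of $\cG$.

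\begin{lemma}\label{tropical}
The function $\mathbf t\circ P$ is locally constant on $U$.
\end{lemma}

\begin{proof}
Otherwise it is nonconstant on the skeleton of some open annulus. Lift $P$ to $\tilde P\in\tilde G$ there. Shrink the annulus so that the images in $E$ of $\tilde P$ and of the periods have constant reduction. Then $\Phi$ and $p=\val\tilde P$ are affine functions, with rational coefficients, of the coordinate $x$ on the skeleton. Put $t=\Phi^{-1}p$. The canonical metric has potential $p^t\Phi^{-1}p$, whose second derivative is $2\,t'^{\,t}\Phi t'$. After shrinking again, $\mu_v$ is therefore a smooth positive density on the skeleton. Below, $\chi\ge0$ is a smooth bump function of $x$.

\emph{Case 1: $g_0=1$.} Choose $m\geq1$ killing the reductions in $E$ of $\tilde P$ and $\iota(1)$. For $a\in\tilde G$, let $\rho(a)\in[0,1]$ be the distance to the origin of the image of $ma$ in $E$. Choose $\rho_0<1$ bounding $\rho(\tilde P)$ and $\rho(\iota(1))$ on the support of $\chi$. The function $\phi=\chi\cdot(1-\max(\rho,\rho_0))$ descends to $\cA$, and it equals $(1-\rho_0)\chi$ along every $nP$. For a large prime $l$, its average over $nP+A[l]$ is at most half of this. This contradicts \eqref{equi}.

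\emph{Case 2: $g_0=2$ and $t$ moves on a line.} The line is rational, so $\gamma\cdot t$ is constant for a primitive $\gamma\in\Z^2$. The integral of $\chi\,e(\gamma\cdot\mathbf t)$ along $nP$ has constant nonzero modulus. It changes sign under translation by a suitable $\xi\in A[2]$. This contradicts \eqref{equi}.

\emph{Case 3: $g_0=2$ and $t$ is curved.} Some $\gamma\cdot t$ with $\gamma\in\Z^2$ has a nondegenerate critical point, with critical value $\vartheta$. Take $\phi=\chi\cos(2\pi\gamma\cdot\mathbf t+\alpha)$, with $\chi$ supported near this point. For a suitable $\alpha$, stationary phase gives
\begin{equation}\label{phase}
\int\phi(nP)\,d\mu_v=-c\,n^{-1/2}\cos(2\pi n\vartheta)+O(n^{-3/2}),\qquad c>0 .
\end{equation}

We check that $\phi$ defines an integrable bundle $\bar N$. Compactly supported rational piecewise linear functions of $(x,\val)$ modulo periods are model functions \cite{GM}. By a partition of unity, $\phi$ is a smooth function of finitely many of them, say $f_1,\dots,f_m$. A smooth function on a cube is a multiple of a difference of two convex functions with gradients in $\{p_j\ge0,\ \sum p_j\le1\}$. Each of these, evaluated at the $f_j$, is a uniform limit of maxima of rational convex combinations of $0,f_1,\dots,f_m$ plus constants. So it is semipositive relative to any model for which $0$ and all the $f_j$ are. This proves integrability, and $c(\bar N)=0$ by \eqref{equi} and \eqref{phase}.

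Take $\epsilon\asymp N^{-1/2}$ with a small constant, and let $f$ be a nonzero small section of $k$ times \eqref{big}. For $\gg N$ integers $n\in[N,2N]$ we have $\cos2\pi n\vartheta\ge\frac12$. For such $n$ and large $j$, the height of $nP(s_j)$ for \eqref{big} is at most $-c'/N$, with $c'>0$. Let $m$ be the multiplicity of $f$ at $nP$, and consider its leading Taylor term on the fiber over $s_j$.

At a finite place this term is integral with respect to $\Lie\cG$. Indeed, on a translate of the formal group, $\phi$ is constant and $L$ has a frame of constant norm. At an infinite place it has norm at most $N^me^{Ck/N^2}$, by Cauchy's estimate on a ball of Hodge radius $1/N$. Since the $s_j$ have bounded height, the product formula gives
$$0\le-c'k/N+m\log N+Cm+Ck/N^2 .$$
Thus $m\gg k/(N\log N)$. As $d(\dv f)\ll k$, this contradicts Lemma \ref{zero}.
\end{proof}

\subsection{Proof of Proposition \ref{normalize}}
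In codimension one, $\cG$ is the identity component of the N\'eron model. So a multiple of $P$ extends to $\cG$ outside finitely many closed points. By Lemma \ref{tropical}, after a further multiplication, $P(s)$ is an integral point of $\cG$ for every finite place $v$ and every $s\in S(\bar K_v)$. Let $\cM$ be a projective compactification of $\cG$ over $\cS$, and blow up $\cS$ until $P$ is a morphism to $\cM$. Every closed point is a specialization of such an $s$, so (N1) holds. Now $\bar M$ is the Hermitian line bundle $P^*\bar\cL$.

Let $C$ be a curve as in (N2). Some $\xi\in A[2]$ lies outside the identity component at its generic point. Let $\cM'$ be the normalization of $\cM$ in the cover $[2]:A\to A$. It carries an action of $A[2]$, and it contains $\cG$ by Zariski's main theorem. The open subsets $\cG_C$ and $\xi+\cG_C$ of $\cM'_C$ are irreducible with distinct generic points, hence disjoint. Blow up the closure of $\cG_C$, and let $\bar N$ be the resulting Cartier divisor, with a Green function $g_N$. The divisor pulls back to $C$ under $nP$, and to $0$ under $nP+\xi$. Hence
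$$\bar M\cdot\big((nP)^*\bar N-(nP+\xi)^*\bar N\big)=\widehat\deg(\bar M|_C)+\tfrac12\int_\Sigma\big(g_N(nP)-g_N(nP+\xi)\big)\,c_1(\bar M).$$
Along $n=n_i$ the left side tends to zero by \eqref{equi}. So does the integral, because $g_N=O(y)$ and $\int y\,c_1(\bar M)<\infty$. Therefore $\widehat\deg(\bar M|_C)=0$.

This degree is a positive multiple of the N\'eron--Tate height of the image of $P$ in the abelian quotient of $\cG$ over the global field $k(C)$. So that image is torsion, and (N2) holds for a multiple of $P$. By Theorem \ref{MZ}, one more multiplication gives (N3). \qed

\section{The Green current}\label{green}

In this section we construct $\fg$. It is an explicit version of the canonical Green current of the zero section; compare \cite{BGS,Le,MR}. The representative is chosen to be integrable at the cusps and to have a positive leading term. Constants here and in \S\ref{intersection} may depend on $r_0$.

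Write a nontrivial character of the fibers as $e_\gamma=e(p)$, with $p=\gamma\cdot(b_1,b_2)$ and $\gamma\in\Z^4$. We also regard $\gamma$ as the vector in $\C^2$ with $p=\operatorname{Re}(\bar\gamma^tY^{-1}x)$. Put
$$a=|\gamma|^2,\qquad\kappa=\theta\bar\gamma,\qquad X=[\beta,\kappa]+[\kappa,\beta].$$
A superscript $\perp$ means that $\beta$ and $\kappa$ are replaced by their components orthogonal to $\C\gamma$. By \eqref{nabla} and Poisson summation,
\begin{align*}
\nu_t&:=\sum_\lambda e^{-\pi|x+\lambda|^2/t}\Big(\frac{[\nabla(x+\lambda),\nabla(x+\lambda)]}{t^2}+\frac{c_1}t\Big)=\omega+\sum_{\gamma\ne0}\nu_{t,\gamma},\\
\nu_{t,\gamma}&=e_\gamma\,e^{-\pi ta}\big(\omega-itX-t^2[\kappa,\kappa]\big).
\end{align*}
Set $t_0=r_0^2/y$, and define
\begin{equation}\label{gdef}
\fg=\int_0^{t_0}(\nu_t-\omega)\,dt+\sum_{\gamma\ne0}\fg_\gamma,\qquad
\fg_\gamma=\int_{t_0}^\infty\nu_{t,\gamma}\,dt+dd^c\Big(\frac{e_\gamma e^{-\pi t_0a}}{\pi^2a^2}\Big).
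\end{equation}
Put $\Omega=y\log(2y)\,\omega+\sqrt y\,\omega_0$, and let $\dist$ denote the $\|\cdot\|$-distance to the period lattice.

\begin{prop}\label{gprop}
\begin{enumerate}
\item[(a)] The current $\fg$ is even, $\Av\fg=0$, and $dd^c\fg+\delta_O=\omega^2/2$.
\item[(b)] We have $\sum_\gamma|\fg_\gamma|\ll\Omega$. The part of $\fg_\gamma$ that is quadratic in $\beta,\bar\beta$ is $e_\gamma e^{-\pi t_0a}\omega^\perp/(\pi a)$.
\item[(c)] We have $|\fg|\ll(1+\dist^{-2})\Omega$. Near $O$, the current $\fg$ differs from
\begin{equation}\label{EG}
\frac{[\nabla x,\nabla x]}{\pi|x|^2}-c_1\log|x|^2
\end{equation}
by a smooth form that is $O(\Omega)$.
\end{enumerate}
\end{prop}

\begin{proof}
Direct differentiation gives
$$\partial p=\tfrac12\bar\gamma^tY^{-1}\beta,\quad\partial a=-\bar\gamma^tY^{-1}\kappa,\quad dd^cp=-X/2\pi,\quad dd^ca=2[\kappa,\kappa]/\pi .$$
It follows that
\begin{equation}\label{perp}
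g_\gamma:=\int_0^\infty\nu_{t,\gamma}\,dt+dd^c\frac{e_\gamma}{\pi^2a^2}
=e_\gamma\Big(\frac{\omega^\perp}{\pi a}-\frac{2iX^\perp}{\pi^2a^2}-\frac{6[\kappa,\kappa]^\perp}{\pi^3a^3}\Big).
\end{equation}
The $\gamma$-th Fourier component of $\fg$ differs from $g_\gamma$ by a $dd^c$-exact form. Since $\delta_O=\sum_\gamma e_\gamma\omega^2/2$, part (a) will follow from $dd^cg_\gamma=-e_\gamma\omega^2/2$.

To prove this, use ${\rm Sp}_4(\R)$ to make $p$ the first coordinate of $b_2$. For real $c$ put
$$\rho_c=\frac{p-c}a=\Im(x_1-c\tau_{11})-\frac{Y_{12}\Im(x_2-c\tau_{12})}{Y_{22}},\qquad
\omega_c=2\pi\,dd^c\,\frac{(\Im(x_2-c\tau_{12}))^2}{Y_{22}} .$$
The form $\omega_c$ has rank one and equals $\omega^\perp$ where $p=c$. Its derivative $\omega_c'$ in $c$ is a constant multiple of $dd^c\rho_c$, so $dd^c\rho_c\wedge\omega_c=0$. Hence
$$dd^c\big(\max(\rho_c,0)\,\omega_c\big)=\tfrac1{4\pi}\,\delta(p-c)\,\omega^2/2 .$$
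Integrating against $e^{sc}\,dc$, with $\operatorname{Re}s>0$, we get
$$dd^c\Big(\frac{e^{sp}}a\Big(\frac{\omega_p}{s^2}-\frac{2\omega_p'}{s^3}+\frac{3\omega_p''}{s^4}\Big)\Big)=\frac{e^{sp}}{4\pi}\,\frac{\omega^2}2 .$$
Here $\omega_p'=-2X^\perp/a$ and $\omega_p''=8[\kappa,\kappa]^\perp/a^2$. Letting $s\to2\pi i$ proves (a).

For (b), put $\xi=\pi t_0a$, and measure base directions in the hyperbolic metric. Then $|\kappa|\ll\sqrt a$. The difference $\fg_\gamma-e^{-\xi}g_\gamma$ has no quadratic part, and each of its terms contains a factor $\xi$. So it is $O(e^{-\xi/2}a^{-1}(\omega+\omega_0/y))$. By \eqref{perp}, it is enough to show that, near a cusp,
\begin{equation}\label{sums}
\sum_\gamma e^{-\xi/2}a^{-1}\ll y\log2y,\qquad\sum_\gamma e^{-\xi/2}a^{-3}|\kappa^\perp|^2\ll\sqrt y .
\end{equation}
The vectors $\gamma$ are $i(m+\tau m')$ with $m,m'\in\Z^2$. For bounded $\operatorname{Re}\sigma$,
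$$a\asymp y^{-1}|m_\tor|_e^2+|m_\ab|_e^2+|m'_\ab|_e^2+y|m'_\tor|_e^2 .$$
This gives the first bound. Together with $|\kappa|^2\ll a$, it also gives the second for the sum over $\gamma\notin i\Z^{g_0}$. If $\gamma=im$ with $m\in\Z^{g_0}$, then $\kappa=\frac12(B+O(q))Y^{-1}m\,d\sigma$. The vector $BY^{-1}m$ is parallel to $m$ when $g_0=1$, and makes an angle $O(1/y)$ with $m$ when $g_0=2$. So $|\kappa^\perp|\ll\sqrt a/y$, and these terms contribute $O(1)$. This proves \eqref{sums}.

Part (c) follows from (b) and \eqref{nabla} on carrying out the first integral in \eqref{gdef}.
\end{proof}

\section{Intersection with the zero section}\label{intersection}

In this section we prove Theorem \ref{upper}. We use the arithmetic Chow groups of \cite{GS}, with rational coefficients.

\subsection{Two estimates}
Choose a smooth metric on $\Lie\cG$ over $\bar S(\C)$ that equals the Hodge metric outside small discs around the cusps. For this metric, \eqref{EG} is the Euler--Green form of \cite[\S3]{BGS}. Its $dd^c$ is minus the current of the zero section, because the second Chern form vanishes on a curve. Cutting it off in a thin neighborhood of $O$ gives an even Green current $g^\sharp$ for $O$ on $\cG(\C)$. Put
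$$\hat O=(O,g^\sharp),\qquad H(n)=\widehat\deg\,(nP)^*\hat O .$$
By (N3), the cycle $Z_n=\cG[n]-O$ does not meet $P$ over $K$. Let $I_n$ be its finite intersection number with $P$. Near $O$, the form $[n]^*g^\sharp-g^\sharp=-c_1\log n^2$ is smooth. Therefore
\begin{equation}\label{HI}
H(n)-H(1)=I_n+\tfrac12\int_\Sigma P^*([n]^*g^\sharp-g^\sharp).
\end{equation}

\begin{lemma}\label{finite}
We have $I_n\ge-C\log^2n$ for $n\ge2$.
\end{lemma}

\begin{proof}
Write the ideal of $(nP)^{-1}(O)$ as $\mathcal I_n=\cO(-D_n)\mathcal J_n$, with $\mathcal J_n$ of finite colength. By (N3), the effective divisor $V_n=D_n-D_1$ is vertical. It is supported on curves along which $P$ is torsion, and these are finite in number because $\deg M>0$. Its multiplicities are $O(\log n)$, by the usual formula for valuations of multiples in a formal group.

Let $\chi$ denote the alternating sum of the logarithms of the orders of cohomology groups. Then $I_n$ is $\chi$ of the derived pullback under $P$ of $\ker(\cO_{\cG[n]}\to\cO_O)$. Put $\mathcal E=\det(\Lie\cG)^\vee$. The local Koszul complexes show that the derived pullback of $\cO_{\cG[n]}$ has homology
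$$H_0=\cO/\mathcal I_n,\qquad H_1=\mathcal E(D_n)/\mathcal E .$$
The map on $H_0$ is surjective, and its kernel satisfies $\chi(\mathcal I_1/\mathcal I_n)\ge\chi(\cO(-D_1)|_{V_n})-C$. The map on $H_1$, restricted to the fixed subsheaf $\mathcal E(D_1)/\mathcal E$, is multiplication by $\det d[n]=n^2$. So its index is $\chi(\mathcal E(D_n)|_{V_n})+O(\log n)$. By Riemann--Roch, both Euler characteristics on $V_n$ are $O(\log^2n)$.
\end{proof}

The next lemma is the only place in this section where small points are used.

\begin{lemma}\label{growth}
We have $H(n)=O(n^2)$.
\end{lemma}

\begin{proof}
Take a projective model $\cM\supset\cG$ that is smooth over $K$, and blow up $O$, with exceptional divisor $E$. On the regular locus, the key formula for blow-ups shows that $\hat O$ pulls back to
$$\hat c_1(\bar E)\cdot\big(\hat c_1(\overline{\Lie\cG})-\hat c_1(\bar E)\big)+(0,\eta').$$
Here $\eta'$ is a smooth form on a compact manifold. Write both line bundles as differences of ample Hermitian ones. We get $|H(n)|\ll(Q^*\bar D)^2+\deg Q^*D$ for a fixed ample $\bar D$, where $Q$ is the lift of $nP$ to a blow-up of $\cS$.

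Now $\deg Q^*D\ll n^2$. The essential minimum of $Q^*\bar D$ is bounded independently of $n$, because the $s_j$ have bounded height and $\hhat(nP(s_j))\to0$. Zhang's inequality then gives $(Q^*\bar D)^2\ll n^2$.
\end{proof}

\subsection{A rational equivalence}
We write $\equiv$ for equality modulo the images of $\partial$ and $\bar\partial$. Fix a cutoff function $\chi$ on $\bar S(\C)$, supported in small discs $\D$ around the cusps. We require that $\chi=1$ on a neighborhood of the closed discs where the metric was changed, and that $P$ has no zero in the punctured discs $\D^*$.

\begin{lemma}\label{chain}
There is a $(1,1)$-form $\eta$, smooth on $\cA(\C)$ and near the toric part of each cusp fiber, with the following properties.
\begin{enumerate}
\item[(a)] The number $H(2n)-16H(n)-\frac12\int_\Sigma(nP)^*\eta$ is independent of $n$.
\item[(b)] We have $|\eta|\ll y\,\omega_{\rm FS}$ for the Fubini--Study form of some projective model of $\cA$.
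\item[(c)] The current $\psi=\eta+([2]^*-16)(\fg-g^\sharp)$ is $dd^c$-closed on $\cA(\C)$, and $\Av\psi$ has no part quadratic in $\beta,\bar\beta$. Over a neighborhood of the support of $1-\chi$, it is smooth and equal to $\Av\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cycle $Z=A[2]-16\,O$ vanishes in ${\rm CH}_0(A)_{\mathbb Q}$, because the ideal of cycles of degree zero is nilpotent for the Pontryagin product \cite{Bl}. Write $Z=\dv\fc$, where $\fc$ is a $\mathbb Q$-linear combination of rational functions on curves in $A$. Since $\sum_{\xi\in A[2]}t_\xi Z=0$, we may subtract from $\fc$ the average of its translates. So assume $\sum t_\xi\fc=0$.

On $\cG$ we have $\dv\fc=\cG[2]-16\,O-N$. Here $N$ consists of divisors $N_C$ in $\cG_C$, for finitely many curves $C\subset\cS$, and of fibers over closed points. If $\cG$ is generically abelian along $C$, then $\sum t_\xi N_C=0$ over $k(C)$. Each $t_\xi N_C-N_C$ is torsion in the Picard group, so $N_C$ is too. We remove it by adding to $\fc$ a function on $\cG_C$. For the other curves, the class of $N_C$ comes from the abelian quotient over $k(C)$. In the same way we move $N_C$ off the toric part.

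Over the normalization of such a curve, the toric part extends to a torus \cite[I.2.9]{FC}. It contains all the $nP$, by (N2). The restriction of $N_C$ to this torus is a sum of fibers. Hence the finite intersection number of $N$ with $nP$ does not depend on $n$.

Because $A[2]$ is rational, $([2]^*-16)g^\sharp$ has compact support in the N\'eron model over $\bar S(\C)$. On a smooth compactification of that model,
$$([2]^*-16)g^\sharp+\log|\fc|^2$$
is a Green current for a cycle that lies over the cusps and restricts to $N$ on $\cG$. It is $\equiv$ to a form $\eta$ which, on a resolution of that cycle, has the shape $\sum\alpha_j\log|z_j|^2+\alpha$ with $\alpha_j,\alpha$ smooth \cite[Chapter II]{So}. This gives (b). Since $[2]^*\hat O-16\hat O=(N,\eta)$, it also gives (a).

We have $\psi\equiv\log|\fc|^2+([2]^*-16)\fg$. By Proposition \ref{gprop}(a), the right side is $dd^c$-closed, and its average vanishes outside finitely many fibers. If $u$ is an invariant current of degree one, $\partial u$ and $\bar\partial u$ have no quadratic part. This proves the first sentence of (c).

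Away from the discs where the metric was changed, $\psi$ is smooth. Translations act trivially on $R^q\pi_*\Omega^p_{\cA/S}$, so $1-\Av$ kills $R^q\pi_*\Omega^p_\cA$. The forms of average zero therefore make up exact complexes of fine sheaves on the base, both for $\bar\partial$ and for $\partial$. Put $\psi_1=\psi-\Av\psi$. Then $\partial\psi_1=\bar\partial\alpha$ for a $(2,0)$-form $\alpha$ of average zero. The form $\partial\alpha$ is holomorphic, hence zero, so $\alpha=\partial v$. Then $\psi_1+\bar\partial v=\partial u$ for some $u$. Cutting off $u$ and $v$ near the cusps and modifying $\eta$ accordingly gives the rest of (c).
\end{proof}

\subsection{The cusps}
\begin{lemma}\label{cusp}
For $n\ne0$, the integral $\int_\Sigma P^*([n]^*\varphi-\varphi)$ is $O(n^2)$ if $\varphi=\fg-g^\sharp$. It is an affine function of $n$ if $\varphi=\psi$.
\end{lemma}

\begin{proof}
With the factor $1-\chi$ inserted, this follows from the smoothness of $\varphi$ and Lemma \ref{chain}(c). So fix a cusp. Choose $z$ with $z_\ab(0)=0$, and with $z(0)=0$ if $P$ vanishes at the cusp. For $\zeta\in\C$ and $w$ in a small polydisc in $\C^2$, put
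$$Q_{\zeta,w}=\exp(\zeta z+w),\qquad\Psi(\zeta,w)=\int_\D\chi\,Q_{\zeta,w}^*\varphi .$$
The form $\eta$ is smooth along these sections. Regarding $Q$ as a map of all the variables, we have
\begin{equation}\label{Qomega}
Q^*(y\omega)\ll(1+|\zeta|^2)\,\omega_0+|d\zeta|^2+|dw_\tor|_e^2+y\,|dw_\ab|_e^2 .
\end{equation}
By Proposition \ref{gprop}, $\fg$, $g^\sharp$ and their pullbacks by $[2]$ are bounded by $\Omega$ times a function whose mean over $w$ is uniformly bounded.

\emph{Step 1: the Levi form of $\Psi$.} Use the frame $d\sigma/y,d\zeta,dw$, and let the parameters range over a compact set. Every coefficient of $Q^*\varphi$, except that of $dw_\ab\wedge d\bar w_\ab$, then has $L^1$-norm $O(y^{4/5})$ in the parameters. A cutoff function at height $y\asymp y_0$ has bounded hyperbolic derivatives, supported on an area $O(1/y_0)$. Inserting it in Stokes' formula and letting $y_0\to\infty$ gives
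$$dd^c\Psi=\Theta+\Theta',\qquad\Theta=\int_{\D^*}dd^c(\chi\,Q^*\varphi),$$
where $\Theta'$ is a distribution times $dw_\ab\wedge d\bar w_\ab$.

If $\varphi=\psi$, the integrand of $\Theta$ is supported where $\chi$ is not constant. It has degree at most one in $d\zeta$, $dw$ and their conjugates, so $\Theta=0$. If $\varphi=\fg-g^\sharp$, then $dd^c\varphi$ is $\omega^2/2$ minus a smooth form with compact support in $\cG(\C)$. In this case $\Theta$ is closed, since $\omega$ has continuous potentials, and its coefficients are $O(1+|\zeta|^2)$ by \eqref{Qomega}.

In both cases $\Theta'$ is closed. So $\Theta'=dd^ck$ for a distribution $k$ in $w_\ab$ alone, with $k=0$ if $g_0=2$. Then $\Psi_0=\Psi-k$ has Levi form $\Theta$, and it is a continuous function.

\emph{Step 2: specialization.} By dominated convergence, $\Psi$ is continuous wherever $Q_{\zeta,w}$ misses $\cG[2]$. Taking $\zeta=0$ and $w_\tor\ne0$ shows that $k$ is continuous. We claim that
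\begin{equation}\label{special}
\int_\D\chi\,P^*([n]^*\varphi-\varphi)=\Psi_0(n,0)-\Psi_0(1,0).
\end{equation}
If $z(0)\ne0$, this follows from (N3). If $z(0)=0$, then $[n]^*\varphi-\varphi=O(\Omega)$ near $O$, by the homogeneity of \eqref{EG}. So the left side is the limit of $\Psi(n,nw)-\Psi(1,w)$ as $w\to0$, and \eqref{special} follows again.

\emph{Step 3: growth.} Let $\bar\Psi(\zeta)$ be the mean of $\Psi(\zeta,w)$ against a smooth radial bump function of $w$. By Step 1, $\Psi_0(\zeta,0)-\bar\Psi(\zeta)$ is $O(1+|\zeta|^2)$, and it is constant if $\varphi=\psi$. For $\varphi=\fg-g^\sharp$, the averaged integrand is $O((1+|\zeta|^2)\sqrt y\,\omega_0)$. This proves the first assertion.

Let $\varphi=\psi$. Then $\bar\Psi$ is harmonic. It suffices to show that the mean of $|\bar\Psi|$ over $|\zeta|\le R$ is $o(R^2)$.

On a region $y\le y_0$, the form averaged over $w$ is continuous, and its quadratic part has mean zero on each fiber. The Betti coordinates of $\zeta z$ are real-linear in $\zeta$, so they satisfy Lemma \ref{saddle}(a) for every integral $\gamma\neq0$ and almost every direction of $\zeta$. By the Riemann--Lebesgue lemma, this region contributes $o(R^2)$.

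On $y\ge y_0$, the form $\psi-\eta$ contributes $O(R^2y_0^{-1/2})$. For $\eta$ we use Lemma \ref{chain}(b). The projective embedding is given generically by a vector $\vartheta$ of sections of a power of $\cL$ over $\D$, not identically zero on the cusp fiber. Express $\vartheta$ in the frame \eqref{frame}. Jensen's formula, on a circle of height $cy_0$ for a small $c>0$, gives
$$\int_{y\ge y_0}y\,Q_{\zeta,w}^*\omega_{\rm FS}\ll\frac{C|\zeta|^2}{y_0}+O_{y_0}(1)-\log|\vartheta(\zeta z(0)+w,0)|_e .$$
The logarithm is subharmonic in $\zeta$, so its mean over $w$ and $|\zeta|\le R$ is bounded below. Thus $\eta$ contributes $O(R^2/y_0)+O_{y_0}(1)$. Letting $y_0\to\infty$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{upper}}
Put $J(n)=I_n+\frac12F(n)$. This is an even function with $J(1)=0$. By \eqref{HI},
$$J(n)=H(n)-H(1)+\tfrac12\int_\Sigma P^*([n]^*-1)(\fg-g^\sharp).$$
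So $J(n)=O(n^2)$, by Lemmas \ref{growth} and \ref{cusp}. By Lemma \ref{chain}(a),
$$J(2n)-16J(n)-J(2)=\tfrac12\int_\Sigma P^*([n]^*\psi-\psi).$$
This function of $n$ is affine, even, and zero at $n=1$, so it vanishes. Thus $J(n)+J(2)/15$ is multiplied by $16$ when $n$ is doubled. Being $O(n^2)$, it is zero. Since $J(1)=0$, we get $J=0$, that is, $F(n)=-2I_n$. The theorem follows from Lemma \ref{finite}. \qed

\section{Oscillation}

In this section we prove Theorem \ref{lower}. Assume, to the contrary, that $F(n)\le o(n)$.

The leading part of $F(n)/n^2$ is formally a positive definite function of $n$, and we want to average it against the Fej\'er kernel, as in \cite{BM}. But its value at $n=0$ is infinite. We reduce that value by smoothing along the tangent planes of $b$. The error is controlled by the number of lattice points near $nb(\Sigma)$, and this number is in turn controlled by the Fej\'er averages. Huang \cite{Hu} uses a related self-improving argument to count rational points near hypersurfaces.

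\subsection{The leading terms}
Let $\fk\ge0$ be the part of $\int_0^{t_0}\nu_t\,dt$ that comes from the terms $[\nabla(x+\lambda),\nabla(x+\lambda)]$. Put
$$f_0(n)=\frac12\sum_{\gamma\ne0}\int_\Sigma e(n\gamma\cdot b)\,\frac{e^{-\pi t_0a}}{\pi a}\,P^*\omega^\perp .$$

\begin{lemma}\label{leading}
As $n\to\infty$,
$$\frac1{2n^2}\int_{\Sigma\setminus B_n}(nP)^*\fk-\int_\Sigma\frac{r_0^2}{2y^2}\,dA+f_0(n)\le o(1/n).$$
\end{lemma}

\begin{proof}
By Proposition \ref{gprop}, $\int_{B_n}P^*([n]^*\fg-\fg)$ and $\int_{\Sigma\setminus B_n}P^*\fg$ are $O(\log n)$. Hence $\int_{\Sigma\setminus B_n}(nP)^*\fg\le o(n)$. The pullbacks of $t_0\omega$ and $\sum\fg_\gamma$ have integral $O(1)$ on $B_n$. Next,
$$(nP)^*\fg_\gamma=e(n\gamma\cdot b)\,(n^2c_\gamma+nc_\gamma'+c_\gamma''),$$
where the coefficients are independent of $n$, and are absolutely summable and integrable. By Lemma \ref{saddle}(a) and the Riemann--Lebesgue lemma, $\int_\Sigma(nP)^*\sum\fg_\gamma=2n^2f_0(n)+o(n)$.

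It remains to bound the terms of $\nu_t$ that contain $c_1$. For this we show that
$$\int_{\Sigma\setminus B_n}\log^+\frac1{\dist(nP)}\;\omega_0\ll\log^2n .$$
Cover $\Sigma$ by finitely many discs, and by unit squares in the $\sigma$-planes. On a piece at height $y$, only $O(n^4)$ of the holomorphic maps $nz+\lambda$ come within distance $1$ of zero. Each is $O(n)$ on a larger piece. Each has maximum at least $e^{-Cy}$, by the formulas for $P^*\beta$ in the proof of Lemma \ref{charts}. By Cartan's lemma, $|nz+\lambda|_e\le e^{-x}$ on a set of relative area $O(e^{-cx/(y+\log n)})$. So the integrand has mean $O((y+\log n)\log n)$, which suffices for $y\le n^2$.

If $y\ge n^2$ and we are outside $B_n$, the value of $P$ at the cusp is a non-torsion algebraic point of a torus. Liouville's inequality bounds the integrand by $O(n)$, and the region has area $O(n^{-2})$.
\end{proof}

\subsection{Smoothing along tangent planes}
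Fix $\ell\ge1$. From here on, implied constants are independent of $\ell$ and $r_0$. Let $G\in\R^2$ and $G'\in\R$ be independent random variables with densities $e^{-\pi|\cdot|^2}$, and put $T=\ell/|G'|$. Then $TG$ has the Cauchy law
$$d\nu=\frac{\ell\,dv}{2\pi(\ell^2+|v|^2)^{3/2}} .$$
We choose this law because of the following inequality.

\begin{lemma}\label{cauchy}
Let $R\ge\ell$, and let $h$ be holomorphic on $\{v\in\C^2:|v|\le4R\}$, with $h(0)\neq0$ and $|h|\le e^B|h(0)|$. Then
$$\int_{v\in\R^2,\ |v|\le R}\log|h(v)/h(0)|\,d\nu\ge-CB\ell/R .$$
\end{lemma}

\begin{proof}
By scaling we may take $\ell=1$. Put $\rho=|v|$. The variable $x=(1+\rho^2)^{-1/2}$ is uniform on $(0,1)$. For $\alpha\in\C^*$ and $c=(1+|\alpha|^2)^{-1/2}$, we have $|1-\rho^2/\alpha^2|\ge|1-c^2/x^2|$. Hence
$$\int\log|1-\rho^2/\alpha^2|\,d\nu\ge(1+c)\log(1+c)+(1-c)\log(1-c)\ge0 .$$
If $|\alpha|\le2R$, the part $\rho>R$ of this integral is at most $CR^{-1}\log(4R/|\alpha|)$.

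For a real unit vector $v_0$, write
$$h(\rho v_0)h(-\rho v_0)/h(0)^2=e^{\phi(\rho)}\prod_{|\alpha|\le2R}(1-\rho^2/\alpha^2)\qquad(|\rho|\le2R).$$
Jensen's formula gives $\sum\log(4R/|\alpha|)\le B$. The maximum principle on $|\rho|\le4R$ gives $\operatorname{Re}\phi\le2B$. As $\phi$ is even and $\phi(0)=0$, we get $|\phi|\ll B\rho^2/R^2$ for $0\le\rho\le R$. Finally $\int_{\rho\le R}\rho^2\,d\nu\le R$. Averaging over $v_0$ proves the lemma.
\end{proof}

For $s\in\Sigma$ and a tangent vector $v$, put
$$m_n(r,v)=r^{-2}\sum_{\lambda\in\Z^4}\exp\big(-\pi\|nb+db(v)+\lambda\|^2/r^2\big),\qquad M_n(r,t)=\E\,m_n(r,tG).$$
Here $G$ is placed in the tangent plane by an isometry, and the variable $s$ is suppressed. Split $x=nb+\lambda$ into its tangential and normal parts. Then
\begin{align}
M_n(r,t)&=\frac1{r^2+t^2}\sum_\lambda\exp\Big(-\frac{\pi\|x_{\rm nor}\|^2}{r^2}-\frac{\pi\|x_{\rm tan}\|^2}{r^2+t^2}\Big)\label{primal}\\
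&=\frac{r^2}{y^2}\sum_{\gamma\in\Z^4}\exp\big(-\pi r^2|\gamma|^2/y-\pi t^2\|d(\gamma\cdot b)\|^2\big)\,e(n\gamma\cdot b).\label{dual}
\end{align}
By \eqref{primal},
\begin{equation}\label{trivial}
M_n(r,t)\ll1+t^{-2}\quad(r\le1),\qquad M_n(r,t)\le2M_n(r',t)\quad(r\le r'\le1\le t).
\end{equation}

Put $T_r=\min(T,r^{-1/100})$ and $\tilde m_n(r)=\E\,M_n(r,T_r)$. Let $N>1/r_0$ be a power of $2$, and let $w_N(n)=\max(0,1-|n|/N)$. Define
$$\cW_N=\sum_nw_N(n)\int_{1/N}^{r_0}\Big(\tilde m_n(r)-\frac{r^2}{y^2}\Big)\frac{dr}r,\qquad W(N)=\int_\Sigma\cW_N\,dA .$$
The Fej\'er kernel $K_N(x)=\sum w_N(n)e(nx)$ is nonnegative. So each $\gamma\ne0$ in \eqref{dual} contributes a nonnegative amount to $\cW_N$. The exponential in \eqref{dual} decreases with $r$ and $t$. Keeping only the scales in $[r/6,r/3]$ and the event $T\le\ell$, we get, at every point of $\Sigma$,
\begin{equation}\label{boot}
\sum_nw_N(n)M_n(r,t)\ll Nr^2+\cW_N\qquad(6/N\le r\le3r_0,\ t\ge\ell).
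\end{equation}

\subsection{The cost of smoothing}
Put
$$\mathcal E_n=\int_\Sigma\int_{1/N}^{r_0}\tilde m_n(r)\,\frac{dr}r\,dA-\frac1{2n^2}\int_{\Sigma\setminus B_n}(nP)^*\fk .$$

\begin{prop}\label{cost}
Let $Q<N$ be a power of $2$, large in terms of $\ell$ and $r_0$, and let $N'=\min(4Q,N)$. Then
$$\sum_{Q\le n<2Q}w_N(n)\max(\mathcal E_n,0)\ll r_0^{0.9}+\ell\,Q^{-1/300}\,(1+W(N'))\log N .$$
\end{prop}

\begin{proof}
We use the partition of Lemma \ref{charts}. The discs with $\delta_i<Q^{-3/5}$ have area $O(Q^{-6/5})$. Since $\fk\ge0$ and $\tilde m_n\ll1$, they contribute $O(Q^{-1/5}\log N)$. Fix one of the other discs $U$, with radius $\delta$ and cutoff $\chi$, and omit its weight. Put
$$D=Q\delta\ge Q^{2/5},\qquad R=D^{0.01},\qquad r_1=D^{-0.9},\qquad r_2=D^{-0.8}.$$
We call a term negligible if it is $O(D^{-10}\delta^2\log N)$.

\emph{Step 1: a single lattice point.} Let $\mathbf e(u)$ be the orthonormal frame obtained by normalizing $db(u)$, and put
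$$F_\lambda(u,v)=\|nb(u)+\mathbf e(u)v+\lambda\|_u^2 .$$
Let $\Lambda_n$ be the set of $\lambda$ with $F_\lambda(u,0)\le9R^2$ somewhere on the support of $\chi$. For $|v|\le R$, the other $\lambda$ contribute negligibly.

For $\lambda\in\Lambda_n$, let $h(v)=\min_uF_\lambda(u,v)$, and let $h(0)=d_\lambda^2$ be attained at $u_\lambda$. Use the affine coordinate $u'$ centered at $u_\lambda$ in which $n\,db(u_\lambda)$ is isometric. By Lemma \ref{charts}(a), for complex $u',v=O(R)$,
$$nb+\mathbf ev+\lambda=nb(u_\lambda)+\lambda+\mathbf e(u_\lambda)(u'+v)+O\big((|u'|+|v|)^2/D\big),$$
and the Gram matrix changes by $O(|u'|/D)$. So the Hessian of $F_\lambda$ in $u'$ is $2I+O((d_\lambda+|u'|+|v|)/D)$. There is a unique critical point $u'=-v+O(R^2/D)$, and it depends holomorphically on $v$. For real $|u'|\ge100R$ we have $F_\lambda\ge|u'|^2/4$.

It follows that $h$ extends holomorphically to $|v|\le4R$, where it is $O(R^2)$. For real $|v|\le R$ and $r\le3$, the expansion above and Laplace's method give
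\begin{gather}
|\sqrt{h(v)}-d_\lambda|\ll(d_\lambda+|v|)^2/D\ll D^{-0.98},\label{shift}\\
\int_U\chi\,r^{-2}e^{-\pi F_\lambda/r^2}\,dA=n^{-2}e^{-\pi h(v)/r^2}\Big(\chi(u_\lambda)+O\Big(\frac{1+d_\lambda+|v|}D\Big)\Big).\label{laplace}
\end{gather}

Put $\cN_n(r)=n^{-2}\sum_{\lambda\in\Lambda_n}e^{-d_\lambda^2/r^2}$. Apply \eqref{laplace} with a cutoff equal to $1$ on $|u|\le\delta/3$. It gives $\cN_n(r)\ll\int_UM_n(3r,\ell)\,dA$ for $r_1\le r\le r_0$. Since $w_N\ll w_{N'}$ on $[Q,2Q)$, we obtain from \eqref{boot}
\begin{equation}\label{count}
\sum_{Q\le n<2Q}w_N(n)\,\cN_n(r)\ll\int_U(Qr^2+\cW_{N'})\,dA\qquad(r_1\le r\le r_0).
\end{equation}

\emph{Step 2: the form $\fk$.} By the Schwarz lemma, $|\theta|\ll|du|/\delta$. Substituting $t=r^2/y$ and using \eqref{nabla}, we get on $U$
\begin{equation}\label{cross}
\frac{(nP)^*\fk}{2n^2}\ge\int_{N^{-3}}^{r_0}\Big(m_n(r,0)-\frac{Cr}D\,m_n(\sqrt2\,r,0)\Big)\frac{dr}r\;dA .
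\end{equation}
Up to negligible terms, $\int_U\chi\,m_n(\sqrt2\,r,0)\,dA\ll\cN_n(r)$.

\emph{Step 3: the scales $r_1\le r\le r_0$.} Here $T_r\le D^{0.009}$. On $|v|>R$, the conditional density of $T_rG$ is at most $D^{-10}$ times the density of $2D^{0.009}G$. So this part is negligible, by \eqref{trivial}. For $|v|\le R$, formulas \eqref{shift} and \eqref{laplace} give, up to negligible terms,
$$\Big|\int_U\chi\,\big(m_n(r,v)-m_n(r,0)\big)\,dA\Big|\ll\frac{(1+|v|)^2}{Dr}\,\cN_n(r).$$
We have $\E(1+|T_rG|)^2\ll r^{-0.02}$. By \eqref{count}, the total cost of these scales, including the error in \eqref{cross}, is at most a constant times
\begin{equation}\label{large}
\int_{r_1}^{r_0}\frac1{Dr^{1.02}}\int_U(Qr^2+\cW_{N'})\,dA\,\frac{dr}r\ll\int_U\Big(\frac{r_0^{0.9}}\delta+D^{-0.08}\cW_{N'}\Big)dA .
\end{equation}

\emph{Step 4: the scales $1/N\le r\le r_1$.} The event $T>D^{0.009}$ has probability $O(\ell D^{-0.009})$, and on it $T_r\ge\ell$. By \eqref{trivial} with $r'=r_2$, and \eqref{boot}, its total contribution is at most a constant times
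\begin{equation}\label{small}
\ell D^{-0.009}\log N\int_U(Qr_2^2+\cW_{N'})\,dA .
\end{equation}
On the complementary event $T_r=T$, and $|v|>R$ is negligible as before. What remains is at most the integral of $m_n(r,v)$ over $|v|\le R$ with respect to $\nu$.

By \eqref{shift}, the $\lambda$ with $d_\lambda>r_1D^{0.001}$ contribute negligibly. For the others we claim that
\begin{equation}\label{log}
\int_{|v|\le R}\int_{1/N}^{r_1}e^{-\pi h(v)/r^2}\,\frac{dr}r\,d\nu\le\int_{N^{-3}}^{r_1}e^{-\pi h(0)/r^2}\,\frac{dr}r+O\Big(\frac{\ell\log N}R\Big).
\end{equation}
Put $E(x)=\int_0^{r_1}e^{-\pi x/r^2}\,dr/r$. Up to $O(N^{-2})$, the inner integral on the left is at most $E(h(v)+N^{-4})$, and the integral on the right is at least $E(h(0)+N^{-4})$. The function $E(x)+\frac12\log x$ has derivative $O(r_1^{-2})$, and $|h(v)-h(0)|\ll D^{-0.07}r_1^2$ by \eqref{shift}. So \eqref{log} follows from Lemma \ref{cauchy}, applied to $h+N^{-4}$ with $B\ll\log N$.

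By \eqref{laplace}, \eqref{cross} and \eqref{log}, the remaining cost for each $n$ is $O(\ell R^{-1}\cN_n(r_2)\log N)$. By \eqref{count}, its sum over $n$ is again bounded by \eqref{small}.

Finally we sum \eqref{large} and \eqref{small} over the discs. By Lemma \ref{charts}, $\sum_i\delta_i^{-1.6}\int_{U_i}dA<\infty$. Also $Qr_2^2=Q^{-0.6}\delta^{-1.6}$ and $D^{-0.009}\le Q^{-1/300}$. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}
Take $\gamma$ as in Lemma \ref{saddle}(b), and let $\vartheta$ be the value of $\gamma\cdot b$ at the saddle. Put
\begin{gather*}
f_N(n)=f_0(n)+\int_\Sigma\int_{1/N}^{r_0}\Big(\tilde m_n(r)-\frac{r^2}{y^2}\Big)\frac{dr}r\,dA,\\
\mathcal T(N)=\sum_nw_N(n)(1+\cos2\pi n\vartheta)f_N(n).
\end{gather*}

We first bound $\mathcal T(N)$ from below. In its Fourier expansion each $\gamma$ appears through $K_N(x)+\frac12K_N(x-\vartheta)+\frac12K_N(x+\vartheta)$, with $x=\gamma\cdot b$, and with a nonnegative coefficient. At the saddle, $P^*\omega^\perp=P^*\omega>0$. In Morse coordinates $\gamma\cdot b-\vartheta=u_1u_2$, and the set $|u_1u_2|\le1/(10N)$ has area $\gg N^{-1}\log N$. On this set $K_N(u_1u_2)\gg N$. So, for large $N$,
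\begin{equation}\label{signal}
\mathcal T(N)\ge c\log N+W(N),
\end{equation}
where $c>0$ is independent of $\ell$ and $r_0$.

We now bound $\mathcal T(N)$ from above. Fix $n$ and let $r\to0$. By Lemma \ref{saddle}(c) and \eqref{primal}, $M_n(r,T_r)$ tends almost everywhere to $0$ if $n\ne0$, and to $T^{-2}$ if $n=0$. Since $\E\,T^{-2}\ll\ell^{-2}$, dominated convergence gives
$$f_N(0)\le(C\ell^{-2}+o(1))\log N,\qquad f_N(n)=o(\log N)\quad(n\ne0).$$
For large $n$, Lemma \ref{leading} gives $f_N(\pm n)\le\mathcal E_n+O(N^{-2})+o(1/n)$. Hence, by Proposition \ref{cost} and \eqref{signal}, for every large fixed $Q_0$ and $N\to\infty$,
\begin{equation}\label{final}
c+\frac{W(N)}{\log N}\le C\ell^{-2}+Cr_0^{0.9}+C\ell\sum_{Q_0\le Q<N}Q^{-1/300}\big(1+W(\min(4Q,N))\big)+o(1).
\end{equation}
The sum runs over powers of $2$.

Fix $\ell$ large and $r_0$ small, so that $C\ell^{-2}+Cr_0^{0.9}<c/2$. Choose $Q_0$ with
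$$C\ell\sum_{Q\ge Q_0}Q^{-1/300}\log4Q\le\tfrac12 .$$
Then \eqref{final} bounds $W(N)/\log N$ by a constant plus half of $\max_{N'\le N}W(N')/\log N'$. Therefore $W(N)=O(\log N)$. With this bound, the sum in \eqref{final} tends to zero as $Q_0\to\infty$, uniformly in $N$. Since $W(N)\ge0$, we get $c\le c/2$. This contradiction proves Theorem \ref{lower}, and with it Theorems \ref{main} and \ref{RBC}. \qed

\end{document}
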